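\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\def\T{\mathcal{T}}
\def\U{\mathcal{U}}
\def\R{\mathcal{R}}
\numberwithin{equation}{section}

\begin{document}

\title[Connected Sums Of Alternating And Torus Links]{The Crossing Number Of Connected Sums Of Alternating And Torus Links}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The crossing number is conjectured to be additive under connected sum. This is known when all summands are alternating, or more generally adequate, and it is also known when all summands are torus links. The two proofs rely on different lower bounds, and neither bound is exact in general when both kinds of summands are present. In this paper we settle the mixed case: the crossing number is additive for every connected sum of adequate links and torus links. More specifically, we allow any summand that has an adequate diagram, or a homogeneous diagram each of whose positive and negative pieces is adequate or attains equality in the Morton--Franks--Williams inequality. Our lower bound is the highest homological degree of the $\mathfrak{sl}_N$ link homology for large $N$. We determine this degree with the help of the resolving trees that Diao, Hetyei and Liu constructed to study the braid index, together with a decomposition theorem of Rose and Wedrich.
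\end{abstract}

\maketitle

\section{Introduction}

Since the time of Tait, knots have been tabulated by their crossing number $c(K)$, and the tables list prime knots only. Whether the crossing number of a composite knot can be read from these tables is one of the oldest problems in the subject. The conjectured answer is that $c(K_1\#K_2)=c(K_1)+c(K_2)$ \cite[Problem 1.65]{Ki}. For arbitrary knots, Lackenby \cite{La} proved that the left side is at least $1/152$ of the right side. Equality has been established by two methods.

The first method comes from the Jones polynomial. Kauffman \cite{Ka}, Murasugi \cite{M1} and Thistlethwaite \cite{T1} used it in 1987 to obtain additivity for alternating links, and the result was soon extended to {\em adequate} links \cite{LT,T2}. Recall that a diagram is adequate if, in both its all-$A$ and its all-$B$ Kauffman state, changing the smoothing at any one crossing decreases the number of circles. Reduced alternating diagrams are adequate. More recently, Kalfagianni and Lee \cite{KL} used the colored Jones polynomials to treat sums of adequate knots with certain Whitehead doubles.

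The second method counts Seifert circles. A knot of genus $g$ and braid index $b$ has at least $2g+b-1$ crossings, and Diao \cite{Di} showed that the crossing number is additive on the knots attaining this bound, which he called knots of deficiency zero. Gruber \cite{Gr} obtained a similar result. These knots include the torus knots, for which $c(T(p,r))=(p-1)r$ when $2\le p\le r$ \cite{M2}. Further families were found by Gonz\'alez-Meneses and Manch\'on \cite{GM} and by Alekseev \cite{Al}.

The two methods do not combine. For example, let $K$ be the twist knot with $2k+1$ crossings, so that $g=1$ and $b=k+1$. For $K\#T(p,r)$ the second bound falls short of the expected crossing number by $k-1$. The colored Jones bound of \cite{KL} falls short by $(p-2)r/2$, since the Jones slopes of $T(p,r)$ are $0$ and $pr$ \cite{Ga}. To our knowledge, additivity has remained open for the sum of an alternating knot and a torus knot. Our first result settles this case.

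\begin{theorem}\label{main}
Suppose that each of $L_1,\dots,L_k$ is an adequate link (for instance an alternating link), a torus link, or more generally the closure of a positive braid containing a full twist or the mirror image of such a closure. Then
$$c(L_1\#\cdots\#L_k)=c(L_1)+\cdots+c(L_k).$$
\end{theorem}

All links in this paper are oriented, and connected sums may be taken along any components. We deduce Theorem \ref{main} from a statement about diagrams. Write $c_+(D)$, $c_-(D)$ and $s(D)$ for the numbers of positive crossings, negative crossings and Seifert circles of a diagram $D$. The Morton--Franks--Williams inequality \cite{FW,Mo} says that the $a$-span of the HOMFLY polynomial of $D$ is at most $2s(D)-2$, and we call $D$ {\em sharp} if equality holds. The Seifert graph of $D$ has a vertex for each Seifert circle and an edge for each crossing. The diagram is {\em homogeneous} \cite{Cr} if no cycle of this graph contains crossings of both signs. If we smooth all negative crossings of $D$, we obtain a positive diagram whose connected pieces we call the {\em positive layers} of $D$. The {\em negative layers} are defined in the same way.

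\begin{theorem}\label{main2}
For $1\le i\le k$, let $D_i$ be a diagram of $L_i$ such that either
\begin{enumerate}
\item $D_i$ is adequate, or
\item $D_i$ is homogeneous and each of its layers is adequate or sharp.
\end{enumerate}
Then every diagram of $L=L_1\#\cdots\#L_k$ has at least $\sum_i c_+(D_i)$ positive crossings and at least $\sum_i c_-(D_i)$ negative crossings. In particular, each $D_i$ is a minimal diagram and $c(L)=\sum_i c(L_i)$.
\end{theorem}

Condition (2) holds for the closed braids of \cite{GM}, which are positive and sharp. It also holds for the locally twisted homogeneous diagrams of \cite{Al}, since their layers are again locally twisted, hence sharp. We do not claim that it covers every link of deficiency zero, and we do not settle the additivity conjecture in general.

The proof has two ingredients. The first is a lower bound for $c_+(D)$ that is additive under connected sum, namely the highest homological degree of the $\mathfrak{sl}_N$ homology of Khovanov and Rozansky \cite{KR}. For $N=2$, the idea of bounding the crossing number by homological degrees, and the fact that the bound is exact for adequate diagrams, are due to Khovanov \cite[Section 7.7]{Kh}. The second and main ingredient is that for large $N$ the bound is also exact for every sharp positive diagram. Here we borrow the key idea of Diao, Hetyei and Liu \cite{DHL}. They build a resolving tree in which only very special leaves reach the extreme power of $a$, and they rule out cancellation among these leaves by maximizing the number of smoothed crossings. We show that the same leaves determine a homological degree. For torus links and for braids with a full twist, related information about the triply graded homology was obtained by other methods in \cite{GHMN,HM}.

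The rest of the paper is arranged as follows. In Section \ref{s2} we recall the resolving trees of \cite{DHL}. In Section \ref{s3} we define the {\em height} of a link and show that it is additive. In Section \ref{s4} we compute the height for the diagrams we need. The two theorems are proved in Section \ref{s5}, and Section \ref{s6} contains some extensions.

\section{HOMFLY polynomial and extremal leaves}\label{s2}

We will often let a diagram stand for the link it represents. We write $c(D)$ for the number of crossings of $D$, $w(D)$ for its writhe, $\gamma(D)$ for its number of link components and $D^*$ for its mirror image. Let $D_+$, $D_-$, $D_0$ denote diagrams that agree except at one place, where they have a positive crossing, a negative crossing and the oriented smoothing respectively. The HOMFLY polynomial equals $1$ on the unknot and satisfies
\begin{equation}\label{skein}
P(D_+)=a^{-2}P(D_-)+a^{-1}zP(D_0).
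\end{equation}
By \cite{Mo}, every exponent of $a$ in $P(D)$ lies between $1-s(D)-w(D)$ and $s(D)-w(D)-1$. So $D$ is sharp exactly when both of these exponents occur.

A {\em resolving tree} of $D$ is a rooted binary tree of diagrams with root $D$ whose leaves are diagrams of trivial links. The two children of an internal vertex are obtained by flipping and by smoothing one of its crossings. We require that no crossing be used twice along a path from the root. For a leaf $\U$, let $f(\U)$ and $m(\U)$ be the numbers of flips and smoothings on the path to $\U$. The following is the result of \cite{DHL} that we need.

\begin{proposition}[Diao--Hetyei--Liu]\label{castle}
Every diagram $D$ has a resolving tree $\T(D)$ such that each leaf $\U$ satisfies
\begin{equation}\label{leaf}
\gamma(\U)-w(\U)\le s(D),
\end{equation}
and such that, whenever equality holds, no component of $\U$ crosses itself.
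\end{proposition}

This is the tree produced by Algorithm N of \cite[Section 4]{DHL}. The algorithm traces the components one at a time and starts each on the ground floor of a {\em castle}, a part of the diagram that behaves like a braid. In the numbering of the arXiv version, (\ref{leaf}) is established in the proof of \cite[Lemma 5.1]{DHL}, and the statement about equality is \cite[Corollary 5.3]{DHL}.

\begin{definition}
A leaf $\U$ of $\T(D)$ is {\em extremal} if equality holds in (\ref{leaf}).
\end{definition}

The writhe of an extremal leaf is twice the sum of the linking numbers of a trivial link. Therefore
\begin{equation}\label{extremal}
w(\U)=0\quad\text{and}\quad\gamma(\U)=s(D)\quad\text{for every extremal leaf }\U.
\end{equation}

\begin{remark}
Theorem \ref{main} needs Proposition \ref{castle} only for closed braids, where it has a short proof in the spirit of Jaeger \cite{Ja}. Start each component at the leftmost top position not yet visited. Say the strand moving to the right at a positive crossing is the overpass (otherwise exchange over and under). Branch exactly at the crossings that are first reached on an underpass. Each leaf is then descending, hence trivial. Suppose a component of a leaf $\U$ consists of $k$ braid strands starting at positions $\pi_1,\dots,\pi_k$ in the order of travel, so that $\pi_{k+1}=\pi_1$ is the smallest. For $i<j$, the signs of the crossings between the $i$-th and $j$-th strands add up to
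$$\tfrac12\big(\operatorname{sgn}(\pi_j-\pi_i)-\operatorname{sgn}(\pi_{j+1}-\pi_{i+1})\big).$$
The sum over all $i<j$ telescopes to $k-1$. Thus $w(\U)=s(D)-\gamma(\U)\ge0$. This gives (\ref{leaf}), with equality only if every component is a single strand.
\end{remark}

\begin{lemma}\label{exists}
If $D$ is a sharp positive diagram, then $\T(D)$ has an extremal leaf.
\end{lemma}

\begin{proof}
Every branching takes place at a positive crossing, so each leaf satisfies
\begin{equation}\label{count}
2f(\U)+m(\U)=c(D)-w(\U),
\end{equation}
and (\ref{skein}) gives
$$P(D)=\sum_{\U}a^{w(\U)-c(D)}z^{m(\U)}\big((a-a^{-1})z^{-1}\big)^{\gamma(\U)-1}.$$
The lowest exponent of $a$ in the term of $\U$ is $1-c(D)-(\gamma(\U)-w(\U))$. Since $D$ is sharp, the exponent $1-c(D)-s(D)$ occurs in $P(D)$. By (\ref{leaf}) it can only come from an extremal leaf.
\end{proof}

\section{Link homology and the height of a link}\label{s3}

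Fix $N\ge2$. We work over $\mathbb{C}$ with the unreduced $\mathfrak{sl}_N$ homology of \cite{KR}. A {\em resolution} of a diagram is obtained by replacing each crossing with either its oriented smoothing or a {\em wide edge}, at which the two strands merge and separate again. We record homological degrees by powers of $t$ and quantum degrees by powers of $q$. We use only the following properties from \cite{KR}. (Some authors use the mirror image of this convention.)

(H1) Each resolution $\Gamma$ is assigned a finite dimensional $q$-graded vector space $V(\Gamma)$. Suppose that $\Gamma_0$ and $\Gamma_1$ differ at just one crossing, where $\Gamma_0$ has the smoothing and $\Gamma_1$ the wide edge. Then there are maps $\chi_0:V(\Gamma_0)\to V(\Gamma_1)$ and $\chi_1:V(\Gamma_1)\to V(\Gamma_0)$, each raising the quantum degree by one. Maps at different crossings commute. These data do not depend on the signs of the crossings.

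(H2) The complex $C_N(D)$ is the sum of the spaces $V(\Gamma)$ over all resolutions of $D$. It is the total complex of the cube formed by the local rules
\begin{align*}
\text{positive crossing:}&\qquad q^{1-N}V(\Gamma_0)\xrightarrow{\ \chi_0\ }t\,q^{-N}V(\Gamma_1),\\
\text{negative crossing:}&\qquad t^{-1}q^{N}V(\Gamma_1)\xrightarrow{\ \chi_1\ }q^{N-1}V(\Gamma_0).
\end{align*}

(H3) The homology $H_N(D)=\bigoplus H_N^{i,j}(D)$ of this complex is a link invariant. Its Poincar\'e polynomial $\R(D)=\sum t^iq^j\dim H_N^{i,j}(D)$ is multiplicative under split union. For the unknot it equals $[N]=q^{1-N}+q^{3-N}+\cdots+q^{N-1}$. At $t=-1$ it equals $[N]P(D)$, evaluated at $a=q^N$ and $z=q-q^{-1}$. In particular $H_N(D)\ne0$, since this value is $N^{\gamma(D)}$ at $q=1$.

(H4) For $N=2$, the graded dimension of $V(\Gamma)$ is $(q+q^{-1})^k$, where $k$ is the number of circles obtained when every wide edge is replaced by the unoriented smoothing.

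We write $H_N^i$ for the part of homological degree $i$. We also need to compare different values of $N$.

\begin{proposition}[Wu, Rose--Wedrich]\label{monotone}
If $2\le M\le N$, then $\dim H_M^i(L)\le\dim H_N^i(L)$ for every link $L$ and every $i$.
\end{proposition}

Indeed, every monic polynomial of degree $N$ defines a deformation of $H_N(L)$, and Wu \cite{Wu} constructed a spectral sequence from $H_N(L)$ to the deformed homology. Rose and Wedrich \cite[Theorem 1.1]{RW} decomposed the deformed homology according to the multiplicities of the roots, preserving the homological grading. For the polynomial $x^M(x-1)^{N-M}$, the summand in which every component of $L$ is assigned the root $0$ is $H_M(L)$.

\begin{definition}
The {\em height} $h(L)$ of a link $L$ is the largest $i$ such that $H_N^i(L)\ne0$ for some $N\ge2$.
\end{definition}

By (H2), the complex $C_N(D)$ vanishes in homological degrees above $c_+(D)$. So the height is finite, and
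\begin{equation}\label{bound}
h(L)\le c_+(D)\quad\text{for every diagram $D$ of $L$.}
\end{equation}
By Proposition \ref{monotone}, $h(L)$ is the highest homological degree of $H_N(L)$ for all large $N$. Hence one value of $N$ serves for any finite set of links. In particular, (H3) shows that the height is additive under split union.

Given a triple $D_+$, $D_-$, $D_0$, let $D_s$ be the diagram with a wide edge in place of the distinguished crossing. Its complex is formed by applying (H2) at the remaining crossings. By (H2) there are short exact sequences of complexes
\begin{align}
0\to t\,q^{-N}C_N(D_s)\to C_N(D_+)&\to q^{1-N}C_N(D_0)\to0,\label{ses1}\\
0\to q^{N-1}C_N(D_0)\to C_N(D_-)&\to t^{-1}q^{N}C_N(D_s)\to0.\label{ses2}
\end{align}
With the quantum shifts omitted, they give exact sequences
\begin{gather}
H_N^i(D_0)\xrightarrow{\ \chi_0\ }H_N^i(D_s)\longrightarrow H_N^{i+1}(D_+),\label{les1}\\
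H_N^i(D_s)\xrightarrow{\ \chi_1\ }H_N^i(D_0)\longrightarrow H_N^i(D_-)\longrightarrow H_N^{i+1}(D_s).\label{les2}
\end{gather}

\begin{lemma}\label{rules}
{\rm(a)} If $h(D_-)>h(D_0)$, then $h(D_+)\ge h(D_-)+2$.

{\rm(b)} If $h(D_+)\le h(D_0)$, then $h(D_-)\ge h(D_0)$.
\end{lemma}

\begin{proof}
Take $N$ large. For (a), let $i=h(D_-)$. Then $H_N^i(D_0)$ and $H_N^{i+1}(D_0)$ vanish. So the nonzero space $H_N^i(D_-)$ injects into $H_N^{i+1}(D_s)$ by (\ref{les2}), and the latter injects into $H_N^{i+2}(D_+)$ by (\ref{les1}).

For (b), let $i=h(D_0)$. Since $H_N^{i+1}(D_+)=0$, the map $\chi_0$ in (\ref{les1}) is onto. If $H_N^i(D_-)$ were zero, the map $\chi_1$ in (\ref{les2}) would be onto as well. Then $\chi_1\chi_0$ would map the nonzero finite dimensional space $H_N^i(D_0)$ onto itself. This is impossible because $\chi_1\chi_0$ raises the quantum degree by two.
\end{proof}

The next statement parallels Rasmussen's connected sum formula for the reduced homology \cite{Ra}. We derive it directly.

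\begin{corollary}\label{additive}
For all links $L_1$ and $L_2$ we have $h(L_1\#L_2)=h(L_1)+h(L_2)$.
\end{corollary}

\begin{proof}
Draw $L_1$ and $L_2$ side by side, so that arcs of the two chosen components are adjacent and run in the same direction. Call this diagram $D_0$. Inserting a crossing of either sign between the two arcs gives diagrams $D_+$ and $D_-$ of $L_1\#L_2$. As $h(D_+)=h(D_-)$, Lemma \ref{rules}(a) shows that this common value is at most $h(D_0)$. By Lemma \ref{rules}(b) it then equals $h(D_0)=h(L_1)+h(L_2)$.
\end{proof}

\section{Resolving trees, layers and heights}\label{s4}

In this section we prove that (\ref{bound}) is an equality for three kinds of diagrams. We first lift the skein relation to an inequality. It is a numerical form of the skein exact sequence of \cite{Ra}. Inequalities between Laurent polynomials are meant coefficient by coefficient.

\begin{lemma}\label{inequality}
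For every $N\ge2$,
$$\R(D_+)\le t^2q^{-2N}\R(D_-)+q^{-N}(q+tq^{-1})\R(D_0),$$
and the two sides agree at $t=-1$.
\end{lemma}

\begin{proof}
The long exact sequences of (\ref{ses1}) and (\ref{ses2}) give
\begin{align*}
\R(D_+)&\le t\,q^{-N}\R(D_s)+q^{1-N}\R(D_0),\\
t^{-1}q^N\R(D_s)&\le\R(D_-)+t^{-1}q^{N-1}\R(D_0).
\end{align*}
Both are equalities at $t=-1$, since the Euler characteristic is additive. Multiply the second by $t^2q^{-2N}$ and substitute it into the first.
\end{proof}

\begin{proposition}\label{positive}
If $D$ is a sharp positive diagram, then $h(D)=c(D)$.
\end{proposition}

\begin{proof}
Put $c=c(D)$ and $s=s(D)$, and fix $N\ge c+s$. We proceed in three steps.

Step 1. Every branching in $\T(D)$ is at a positive crossing, so we may apply Lemma \ref{inequality} at each internal vertex. Since $\R(\U)=[N]^{\gamma(\U)}$ for a leaf $\U$, we get $\R(D)\le B$, where
$$B=\sum_{\U}\big(t^2q^{-2N}\big)^{f(\U)}\big(q^{-N}(q+tq^{-1})\big)^{m(\U)}[N]^{\gamma(\U)}.$$
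Moreover $\R(D)$ and $B$ agree at $t=-1$. In the term of $\U$, the lowest power of $q$ arises only by choosing $tq^{-1}$ from each factor $q+tq^{-1}$ and $q^{1-N}$ from each factor $[N]$. By (\ref{count}), the resulting monomial is
\begin{equation}\label{lowest}
t^{\,c-w(\U)}q^{\,j(\U)},\qquad j(\U)=-N\big(c+\gamma(\U)-w(\U)\big)+\gamma(\U)-m(\U).
\end{equation}

Step 2. If $\U$ is extremal, then (\ref{extremal}) gives
$$j(\U)=-N(c+s)+s-m(\U)\le-N(c+s)+s.$$
If $\U$ is not extremal, then $\gamma(\U)-w(\U)\le s-1$, while $\gamma(\U)\ge1$ and $m(\U)\le c$. Hence
$$j(\U)\ge-N(c+s)+N+1-c>-N(c+s)+s.$$
By Lemma \ref{exists} there is an extremal leaf. So the least value $j_0$ of $j(\U)$ is attained precisely by the extremal leaves with the largest number of smoothings. Let $k\ge1$ be the number of these leaves. Each has writhe zero by (\ref{extremal}), so (\ref{lowest}) shows that the coefficient of $q^{j_0}$ in $B$ is $k\,t^c$.

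Step 3. Since $\R(D)\le B$, we have $H_N^{i,j_0}(D)=0$ for $i\ne c$. Setting $t=-1$ now gives $\dim H_N^{c,j_0}(D)=k$. Thus $h(D)\ge c$, and (\ref{bound}) gives equality.
\end{proof}

For the other two kinds of diagrams we look at the complex itself. The only resolution of $D$ in homological degree $c_+(D)$ has wide edges at the positive crossings and smoothings at the negative ones. We call it the {\em top resolution} $\Gamma$. For a crossing $x$, let $\Gamma_x$ be the resolution that differs from $\Gamma$ only at $x$, and let $I_x$ be the image of the map $V(\Gamma_x)\to V(\Gamma)$. Up to a shift of the quantum degree,
\begin{equation}\label{top}
H_N^{c_+(D)}(D)=V(\Gamma)\Big/\sum_xI_x.
\end{equation}

The following lemma is Khovanov's observation \cite{Kh}. We include the proof because it is short.

\begin{lemma}\label{adequate}
If $D$ is adequate, then $h(D)=c_+(D)$.
\end{lemma}

\begin{proof}
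Take $N=2$. In (H4), the top resolution $\Gamma$ corresponds to the all-$B$ state. If this state has $k$ circles, then $V(\Gamma)$ is nonzero in quantum degree $-k$. By adequacy, each $\Gamma_x$ corresponds to a state with $k-1$ circles, so $I_x$ lies in degrees at least $2-k$. Hence the quotient (\ref{top}) is nonzero.
\end{proof}

\begin{lemma}\label{layers}
Let $D$ be a homogeneous diagram such that $h(E)=c(E)$ for every positive layer $E$ of $D$. Then $h(D)=c_+(D)$.
\end{lemma}

\begin{proof}
Put $k=c_+(D)$, and let $D'$ be obtained from $D$ by smoothing all negative crossings. It represents the split union of the positive layers, so $h(D')=k$. Fix $N$ with $H_N^k(D')\ne0$. The diagrams $D$ and $D'$ have the same top resolution $\Gamma$. Let $W\subset V(\Gamma)$ be the sum of the $I_y$ over the positive crossings $y$. By (\ref{top}), the space $Q=V(\Gamma)/W$ is $H_N^k(D')$, so it is nonzero.

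Let $x$ be a negative crossing of $D$, and let $D'_x$ be obtained from $D'$ by placing a {\em positive} crossing at $x$. The two Seifert circles at $x$ lie in different positive layers, for otherwise $x$ and a path of positive crossings would form a cycle in the Seifert graph. So $x$ is nugatory in $D'_x$. Untwisting it leaves a diagram with $k$ positive crossings, and therefore $H_N^{k+1}(D'_x)=0$.

The top resolution of $D'_x$ is $\Gamma_x$. Applying (\ref{top}) to $D'_x$, we obtain
$$V(\Gamma_x)=\chi_0V(\Gamma)+W_x,$$
where $\chi_0$ is the map at $x$ and $W_x$ is the sum of the images of the maps into $V(\Gamma_x)$ at the positive crossings of $D$. Since maps at different crossings commute, we have $\chi_0W\subset W_x$ and $\chi_1W_x\subset W$. Consequently $\chi_1\chi_0$ induces an endomorphism $\varphi_x$ of $Q$, and the image of $I_x=\chi_1V(\Gamma_x)$ in $Q$ is $\varphi_x(Q)$.

By (\ref{top}) it follows that $H_N^k(D)=Q/\sum_x\varphi_x(Q)$, where $x$ runs over the negative crossings. Each $\varphi_x$ raises the quantum degree by two. So the part of $Q$ of lowest degree survives in the quotient, and $H_N^k(D)\ne0$.
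\end{proof}

\section{The main theorems and their proofs}\label{s5}

We first name the property that the previous section provides.

\begin{definition}
A diagram $D$ is {\em full} if $h(D)=c_+(D)$ and $h(D^*)=c_-(D)$.
\end{definition}

\begin{proposition}\label{full}
The conclusions of Theorem \ref{main2} hold whenever $D_1,\dots,D_k$ are full.
\end{proposition}

\begin{proof}
Let $E$ be any diagram of $L=L_1\#\cdots\#L_k$. By (\ref{bound}) and Corollary \ref{additive},
\begin{align*}
c_+(E)&\ge h(L)=\sum_i h(L_i)=\sum_i c_+(D_i),\\
c_-(E)=c_+(E^*)&\ge h(L^*)=\sum_i h(L_i^*)=\sum_i c_-(D_i).
\end{align*}
Adding these inequalities for a minimal diagram $E$ gives the first step in
$$c(L)\ge\sum_i c(D_i)\ge\sum_i c(L_i)\ge c(L).$$
The last step holds because a connected sum of minimal diagrams of the $L_i$ is a diagram of $L$. Hence equality holds throughout.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
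By Proposition \ref{full}, it suffices to show that a diagram $D$ satisfying (1) or (2) is full. Both conditions are preserved by taking mirror images, so we only need to prove that $h(D)=c_+(D)$.

Case 1. $D$ is adequate. This is Lemma \ref{adequate}.

Case 2. $D$ is homogeneous and each layer is adequate or sharp. Every positive layer $E$ satisfies $h(E)=c(E)$, by Lemma \ref{adequate} if it is adequate and by Proposition \ref{positive} if it is sharp. So Lemma \ref{layers} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
An adequate link has a diagram satisfying (1). The closure $D$ of a positive braid containing a full twist is sharp by \cite[Corollary 2.4]{FW}. It is homogeneous, its only positive layer is $D$ itself, and its negative layers are circles without crossings, which are sharp. Thus $D$ and $D^*$ satisfy (2). Finally, for $2\le p\le r$ the torus link $T(p,r)$ is the closure of $(\sigma_1\cdots\sigma_{p-1})^r$, which contains the full twist $(\sigma_1\cdots\sigma_{p-1})^p$. The theorem now follows from Theorem \ref{main2}.
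\end{proof}

\section{Further discussions}\label{s6}

Since positive and negative crossings are bounded separately, all minimal diagrams of a link in Theorem \ref{main2} have the same writhe, just as for alternating links. Our argument also says something when one summand is arbitrary. We have $h(K)\ge0$ for every link $K$, because $H_2^0(K)\ne0$ by the work of Lee \cite{Le}. The computation in Proposition \ref{full} therefore gives the following.

\begin{corollary}
If $L$ has a full diagram and $K$ is any link, then
$$c(L\#K)\ge c(L)+h(K)+h(K^*)\ge c(L).$$
\end{corollary}

The supply of full diagrams can be enlarged by twisting. To {\em double} a crossing is to replace it by a twist of two crossings of the same sign between parallel strands. To {\em triple} it is to replace it by a twist of three crossings of the same sign between antiparallel strands. Alekseev \cite{Al} conjectured that doubling a crossing of a minimal diagram gives a minimal diagram. The next theorem confirms this for full diagrams.

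\begin{theorem}\label{main3}
If $D$ is full and $E$ is obtained from $D$ by doubling or tripling a crossing $x$, then $E$ is full.
\end{theorem}

\begin{proof}
By mirror symmetry and (\ref{bound}), it suffices to show that $h(E)\ge c_+(E)$. Put $k=c_+(D)=h(D)$, and let $F$ be $D$ with $x$ smoothed. Form the triple $E_+$, $E_-$, $E_0$ at one crossing of the new twist. We write $\simeq$ for isotopy of links.

Case 1. $x$ is positive and is doubled. Then $E_+=E$, $E_0=D$ and $E_-\simeq F$. Since $h(F)\le k-1$, Lemma \ref{rules}(b) forces $h(E)\ge k+1$.

Case 2. $x$ is negative and is doubled. Then $E_-=E$, $E_0=D$ and $E_+\simeq F$. Since $h(F)\le k$, Lemma \ref{rules}(b) gives $h(E)\ge k$.

Case 3. $x$ is positive and is tripled. Then $E_+=E$, $E_-\simeq D$ and $E_0\simeq F$. Since $h(F)\le k-1$, Lemma \ref{rules}(a) gives $h(E)\ge k+2$.

Case 4. $x$ is negative and is tripled. Then $E_-=E$, $E_+\simeq D$ and $E_0\simeq F$. By (\ref{top}), $H_N^k(D)$ is a quotient of $H_N^k(F)$, so $h(F)=k$. Lemma \ref{rules}(b) gives $h(E)\ge k$.
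\end{proof}

Thus Theorem \ref{main2} remains true after any sequence of doublings and triplings of the diagrams $D_i$. It would be interesting to characterize the full diagrams in terms of their Seifert circles. The first case to understand is that of positive diagrams, where adequacy and sharpness are two different sufficient conditions.

\end{document}
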